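\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[text={155mm,235mm},centering]{geometry}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ddbar}{\partial\bar\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\FS}{\mathrm{FS}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rel}{Re}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
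\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Support loci in higher rank]{Cohomological support loci in higher rank
and rational connectedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
This article has two aims. The first is to extend the structure theorem of
Green--Lazarsfeld to vector bundles of arbitrary rank. The second is to establish
the analytic result on which this extension rests, a Schwarz lemma for the moduli
space of bundles on a curve. We state the results, explain the main points of the
proof, and end this introduction with an application to Chern classes.
\smallskip

Let $X$ be a connected complex projective manifold. In rank one the situation is
described by the following classical theorem.

\begin{thm}[\cite{GL91}]\label{GL}
Every irreducible component of the set of $L\in\Pic^0(X)$ such that
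$h^q(X,\Omega^p_X\otimes L)\geq k$ is a translate of an abelian subvariety.
\end{thm}

\noindent
In rank $r$, the Picard variety is replaced by the moduli space $N(X,r)$ of
semistable bundles with vanishing rational Chern classes. This space is projective,
in general singular and reducible, and its points are the unitary flat bundles of
rank $r$. By a \emph{cohomological support locus} we mean a finite intersection of
sets of the form
\begin{equation}\label{locus}
\big\{E\in N(X,r)\ :\ h^q\big(X,\Omega^p_X\otimes U\otimes R(E)\big)\geq k\big\},
\end{equation}
where $U$ is a fixed unitary flat bundle and $R(E)$ is the bundle associated with
$E$ by an algebraic representation $R$ of $\mathrm{GL}_r$. The space $N(X,r)$ itself
is such a locus, and so is the set of bundles with a given determinant.

The problem of finding the analogue of Theorem \ref{GL} in $N(X,r)$ was raised by
Arapura \cite{Ara97}. He observed that even the statement is unclear, since $N(X,r)$
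is far from being an abelian variety. The local theory is well understood. Nadel
\cite{Nad88} showed that near a stable point the moduli space is a quadratic cone,
and Wang \cite{Wan12} showed that the support loci are cut out in this cone by
linear equations, see also \cite{BW15}.

Much less is known globally. Nadel's article also bounds the Kodaira dimension of
compact moduli spaces of stable flat bundles. Arapura proved that on the support
loci of \emph{Higgs} bundles which contain a stable point, the general fibres of
the Hitchin map are abelian varieties. Recently, Tran \cite{Tra26} described the
jump loci of local systems of rank two, using the fact that non-rigid Zariski dense
representations in $\mathrm{PGL}_2$ come from orbifold curves. Finally, if $X$ is a
curve of genus at least two, then $N(X,r)$ is a finite image of the product of the
Jacobian with a unirational Fano variety, see \cite{DN89}.
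\smallskip

\noindent
Our main result says that a similar picture holds in every dimension, in every rank
and for every support locus, provided that we allow \'etale covers of $X$. We call a
unitary flat bundle \emph{primitive} if its fibre is not a direct sum of two or more
nonzero subspaces permuted by the monodromy. Equivalently, the monodromy is
irreducible and is not induced from a proper subgroup.

\begin{thm}\label{main}
Let $Z$ be an irreducible component of a cohomological support locus in $N(X,r)$.
Then there exist
\begin{itemize}
\item connected finite \'etale covers $\pi_j:X_j\to X$ and integers $s_j\geq 1$,
for $j=1,\dots,\ell$, such that $\sum s_j\deg\pi_j=r$,
\item an abelian subvariety $B\subset\prod_j\Pic^0(X_j)$,
\item a rationally connected subvariety $F\subset\prod_j N(X_j,s_j)$,
\end{itemize}
such that the morphism
\begin{equation}\label{mainmap}
B\times F\to N(X,r),\qquad
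\big((L_j),(V_j)\big)\mapsto\bigoplus_j\pi_{j*}(L_j\otimes V_j)
\end{equation}
is finite and has image $Z$. The determinants $\det V_j$ are constant on $F$, and at
a general point of $F$ all the $V_j$ are primitive.
\end{thm}

\noindent
No assumption is made on the singularities of $Z$ or on the stability of its points.
For $r=1$ the variety $F$ is a point, and we recover Theorem \ref{GL}. The next two
consequences are of interest already for the components of the moduli space itself.

\begin{cor}\label{corRC}
Assume that the determinant is constant on $Z$, and that $Z$ contains one primitive
bundle, for example a bundle whose monodromy is Zariski dense in $\mathrm{SL}_r$.
Then $Z$ is rationally connected.
\end{cor}

\begin{cor}\label{corkappa}
The variety $Z$ is uniruled, or it is the image of an abelian variety by a finite
morphism. Every smooth projective model of $Z$ has Kodaira dimension at most zero
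and virtually abelian fundamental group.
\end{cor}

\noindent
We now describe the proof.
\smallskip

\noindent $\bullet$
Let $V$ be a general point of $Z$, assumed here to be stable, and let $\alpha$ be a
harmonic $(0,1)$-form tangent to $Z$ at $V$. By Hodge theory, the straight line of
operators $\dbar+t\alpha$ stays in $Z$. This is the local theory of Nadel and Wang,
and we call \emph{linear} a subvariety with this property. After restriction to a
curve $C\subset X$, we obtain a meromorphic map from the whole vector space $T_VZ$
to $Z$.
\smallskip

\noindent $\bullet$
This map has order of growth at most two. By a theorem of Campana--Winkelmann
\cite{CW16}, order strictly less than two would imply that $Z$ is rationally
connected. Abelian varieties show that two is the critical value, so we have to
control the constant in front of the quadratic term. We show in Section
\ref{techI} that the growth in the direction $\alpha$ is bounded by the $L^2$ norm
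of the \emph{eigenvalues} of $\alpha$. This is strictly smaller than the $L^2$ norm
of $\alpha$, unless $\alpha$ commutes with its adjoint.
\smallskip

\noindent $\bullet$
Suppose that $Z$ dominates a manifold $W$ which is not uniruled. In Section
\ref{techII} the growth estimate gives an upper bound for the Jacobian of
$Z\dashrightarrow W$. Berndtsson's complex Pr\'ekopa theorem gives a lower bound,
and we show that the two bounds coincide. It follows that the directions orthogonal
to the fibres commute with their adjoints. For a primitive bundle they must then be
scalar, and these scalar directions produce the abelian variety $B$.
\smallskip

\noindent
If $Z$ is smooth and all its points are stable, then its natural metric has
semipositive holomorphic sectional curvature, and Matsumura's structure theorem
\cite{Mat22} applies to it. In general this metric lives only on a Zariski open
subset and is not complete. The entire maps above are what allows us to ignore the
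boundary.
\smallskip

Since rational curves preserve classes in the Grothendieck group, Theorem \ref{main}
has the following application. Other results on the Chow-theoretic Chern classes of
families of flat bundles can be found in \cite{Lan21}.

\begin{thm}\label{chern}
The primitive unitary flat bundles on $X$ with given rank and determinant have only
finitely many classes in $K_0(X)$. In particular, they have only finitely many Chern
classes in the integral Chow ring of $X$.
\end{thm}

\noindent
We work throughout with projective manifolds and unitary flat bundles.
Non-projective K\"ahler manifolds and non-unitary local systems are not treated
here.

\tableofcontents

\section*{Notations and conventions}
\begin{itemize}
\item Moduli spaces carry their reduced structure, and subvarieties are closed and
irreducible. A projective variety is rationally connected if it has a rationally
connected resolution.

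\item Given connected projective manifolds $X_j$ and integers $s_j$, we set
$Y:=\bigsqcup X_j$ and $P:=\prod N(X_j,s_j)$. A point $(V_j)$ of $P$ is viewed as a
bundle $V$ on $Y$. It is called stable, or primitive, if every $V_j$ is. The open
set of stable points is $P^s$.

\item The flat connection of a unitary flat bundle $V$ is written $D'+\dbar$. We
denote by $\cH_V$ the space of harmonic $(0,1)$-forms with values in $\End V$. A
form $\alpha=(\alpha_j)\in\cH_V$ is \emph{scalar} if $\alpha_j=b_j\,\Id$ with
$b_j\in H^{0,1}(X_j)$ for every $j$.

\item If the operator $\dbar+\alpha$ is integrable, then $V_\alpha$ is the
holomorphic bundle which it defines.

\item We abbreviate plurisubharmonic by psh, and $d\lambda$ is the Lebesgue measure.
\end{itemize}

\section{Families of unitary flat bundles}\label{families}

\subsection{Preliminaries}
A vector bundle with vanishing rational Chern classes is polystable if and only if
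it is unitary flat. It is stable if and only if, in addition, its monodromy is
irreducible \cite{NS65,Don87,UY86}.

We also use the following results of Simpson \cite{Sim92,Sim94}. A semistable
torsion-free sheaf with vanishing rational Chern classes is locally free, and it is
a successive extension of unitary flat bundles. The space $N(X,r)$ is projective,
and it is a good quotient of a locally closed subscheme $Q$ of a Quot scheme.
Algebraic, resp.\ holomorphic, families of such bundles induce algebraic, resp.\
holomorphic, maps to $N(X,r)$. Hence direct sums, twists, determinants, restrictions
to curves and direct images by finite \'etale maps define morphisms between the
moduli spaces. Near a stable point $V$, the moduli space is the reduced base of the
Kuranishi family, and its tangent space is contained in $H^1(X,\End V)=\cH_V$.

The inequality in \eqref{locus} defines a closed invariant subset of $Q$. Its image
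in $N(X,r)$ is closed. This image is the set \eqref{locus}, because the closure of
every orbit contains the corresponding polystable bundle. So support loci are
Zariski closed.
\smallskip

A \emph{type} is a finite collection $\tau=(\pi_j:X_j\to X,\ s_j)$ of connected
finite \'etale covers and positive integers, with $\sum s_j\deg\pi_j=r$. Since
$\pi_1(X)$ is finitely generated, there are finitely many types up to isomorphism.
Each of them gives a morphism
\[
\Pi_\tau:P_\tau:=\prod_j N(X_j,s_j)\to N(X,r),\qquad
(V_j)\mapsto\bigoplus_j\pi_{j*}V_j .
\]
If $\Pi_\tau((V_j))=E$, then $V_j$ is a direct summand of the polystable bundle
$\pi_j^*E$. Therefore the projective morphism $\Pi_\tau$ has finite fibres, and it
is finite. The trivial type $(\Id_X,r)$ corresponds to the identity. The
non-primitive bundles form the union of the images of the other types, so
primitivity is a Zariski open condition.

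\begin{lemme}\label{type}
For every subvariety $Z\subset N(X,r)$ there exist a type $\tau$ and an irreducible
component $\wt Z$ of $\Pi_\tau^{-1}(Z)$, such that $\Pi_\tau(\wt Z)=Z$ and the
general point of $\wt Z$ is primitive.
\end{lemme}

\begin{proof}
Among the types whose image contains $Z$, choose $\tau$ so that the weight
$\sum\deg\pi_j$ is maximal. Let $\wt Z$ be a component of $\Pi_\tau^{-1}(Z)$ which
maps onto $Z$. If one of the bundles $V_j$ is a nontrivial direct sum, or a direct
image from a nontrivial cover of $X_j$, then $\Pi_\tau((V_j))$ belongs to the image
of a type of larger weight. These images are closed, they are finite in number, and
none of them contains $Z$.
\end{proof}

\subsection{An extension result}
On a unitary flat bundle the Laplace operators of $D'$ and $\dbar$ coincide. In
particular, a form of type $(0,q)$ is harmonic if and only if it is $D'$-closed.

The next lemma is a higher rank form of the main deformation result of \cite{GL91}.
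The case $p=0$ is contained in \cite{Wan12}, and the extension of $(n,q)$-forms by
means of the $\ddbar$-lemma is explained in \cite[\S 2]{CDHP25}. We include a proof
which covers all bidegrees.

\begin{lemme}\label{extension}
Let $G$ be a unitary flat bundle on $X$, and let $\beta\in\cH_G$ satisfy
$\beta\wedge\beta=0$. For $0<|t|\ll1$, the group
$H^q(X,\Omega^p_X\otimes G_{t\beta})$ is isomorphic to the $q$-th cohomology group
of the complex $\big(H^\bullet(X,\Omega^p_X\otimes G),\beta\wedge\big)$.
\end{lemme}

\begin{proof}
Let $I^p\subset K^p\subset A^{p,\bullet}(G)$ be the spaces of smooth $D'$-exact and
$D'$-closed forms. The operator $\dbar_t:=\dbar+t\beta$ anticommutes with $D'$, so
these are subcomplexes, and $D'$ identifies $A^{p,\bullet}(G)/K^p$ with $I^{p+1}$.
The quotient $K^p/I^p$ is the space of harmonic forms, on which $\dbar_t$ acts as
the cup product with $t\beta$. Hence it suffices to show that every complex
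$(I^p,\dbar_t)$ is acyclic for small $t$.

Let $\eta$ be the composition of $\dbar^*$ with the Green operator. By the K\"ahler
identities, $\eta$ preserves $I^p$ and $\dbar\eta+\eta\dbar=\Id$ on this space. Thus
\[
\dbar_t\eta+\eta\dbar_t=\Id+t(\beta\eta+\eta\beta)\qquad\text{on }I^p.
\]
The operator $\beta\eta+\eta\beta$ has order $-1$. So for small $t$ the right-hand
side is invertible on the $L^2$ closure of $I^p$, and then on $I^p$ by regularity.
An automorphism of the complex is therefore homotopic to zero.
\end{proof}

\begin{defn}\label{deflinear}
A subvariety $Z\subset P$ is \emph{linear} if it has a dense Zariski open subset
$Z^\circ\subset Z_{\rm reg}\cap P^s$ with the following property. For all
$V\in Z^\circ$ and $\alpha\in T_VZ\subset\cH_V$, we have $\alpha\wedge\alpha=0$, and
$V_{t\alpha}\in Z$ for $|t|\ll1$.
\end{defn}

\begin{proposition}\label{islinear}
Let $Z$ be an irreducible component of a support locus $\Sigma\subset N(X,r)$. Then
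the subvariety $\wt Z\subset P_\tau$ of Lemma \ref{type} is linear.
\end{proposition}

\begin{proof}
First, $\wt Z$ is a component of $\Pi_\tau^{-1}(\Sigma)$. Indeed, an irreducible
subset of $\Pi_\tau^{-1}(\Sigma)$ containing $\wt Z$ is mapped into $Z$, because $Z$
is a component of $\Sigma$. Let $\wt Z^\circ$ be the set of smooth stable points of
$\wt Z$ which lie on no other component of $\Pi_\tau^{-1}(\Sigma)$, and at which the
finitely many cohomology groups defining $\Sigma$ have their generic dimension.

Take $V\in\wt Z^\circ$ and $\alpha\in T_V\wt Z$. Choose a holomorphic disc in
$\wt Z^\circ$ through $V$ with tangent vector $\alpha$. The Kuranishi family
represents it by integrable operators $\dbar+t\alpha+t^2\alpha_2+\cdots$, so that
$\alpha\wedge\alpha=-\dbar\alpha_2$. On the other hand $\alpha\wedge\alpha$ is
$D'$-closed of type $(0,2)$, hence harmonic. Therefore $\alpha\wedge\alpha=0$, as in
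\cite{Nad88}.

Consider now one of the conditions \eqref{locus} defining $\Sigma$, and set
$G:=U\otimes R(\Pi_\tau(V))$. The form $\alpha$ induces a form $\beta\in\cH_G$ with
$\beta\wedge\beta=0$. Our disc induces a deformation of $G$ with first order term
$\beta$, along which $h^q(X,\Omega^p_X\otimes\,\cdot\,)$ is constant. The cohomology
of this family is computed by a complex of free $\CC\{t\}$-modules whose
differentials are $t\beta\wedge{}+O(t^2)$. Since $h^q$ is constant, the
differentials which enter and leave degree $q$ are zero. So $\beta\wedge$ vanishes
on $H^{q-1}(X,\Omega^p_X\otimes G)$ and on $H^q(X,\Omega^p_X\otimes G)$, and Lemma
\ref{extension} gives
\[
h^q(X,\Omega^p_X\otimes G_{t\beta})=h^q(X,\Omega^p_X\otimes G)
\qquad\text{for }|t|\ll1.
\]
For small $t$ the bundle $V_{t\alpha}$ is stable, and
$G_{t\beta}=U\otimes R(\Pi_\tau(V_{t\alpha}))$. Hence $V_{t\alpha}$ belongs to
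$\Pi_\tau^{-1}(\Sigma)$, which coincides with $\wt Z$ near $V$.
\end{proof}

\begin{remark}\label{restriction}
Choose smooth complete intersection curves $C_j\subset X_j$ such that the maps
$\pi_1(C_j)\to\pi_1(X_j)$ are onto. Restriction to $C:=\bigsqcup C_j$ does not
change the monodromy groups. It therefore defines an injective morphism
$P\to\prod N(C_j,s_j)$, which preserves stability and primitivity. It also induces
an injective map $\cH_V\to\cH_{V|_C}$, since it is injective on the first cohomology
group of any local system.

Consequently, a linear subvariety of $P$ is birational to its image, and this image
is linear. Moreover $\alpha\in\cH_V$ is scalar as soon as $\alpha|_C$ is, as one
sees by considering its trace-free part.
\end{remark}

\section{Technicalities I: potentials on the moduli space of a curve}\label{techI}

In this section $Y=C$ is a disjoint union of compact Riemann surfaces. Then $P^s$ is
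smooth, and $T_VP^s=\cH_V$. Let $\alpha$ be an $\End V$-valued $(0,1)$-form, written
$a\,d\bar\zeta$ in a local coordinate, and let $k$ be a Hermitian metric on $V$. We
set $\alpha^*:=a^*d\zeta$, where the adjoint is taken for $k$, and
\[
\|\alpha\|_k^2:=\int_C\tr(aa^*)\,i\,d\zeta\wedge d\bar\zeta .
\]
If $k$ is a flat metric we simply write $\|\alpha\|$. These norms on the spaces
$\cH_V$ define the usual Hermitian form $\omega$ on $P^s$, cf.\ \cite{AB83}. By
Serre duality $T^*_VP^s=H^0(C,\End V\otimes K_C)$, and the linear form
$\langle\,\cdot\,,\alpha\rangle$ corresponds to the Higgs field $\alpha^*$.

\subsection{Comparison with the Fubini--Study metric}
We will use three standard facts.
\begin{enumerate}
\item[(a)] Consider a holomorphic family of bundles of degree zero, parametrized by
a connected complex manifold and having a stable member. Then the stable members
form the complement of an analytic subset, and the classifying map to $P$ is
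meromorphic.

\item[(b)] On a fixed smooth bundle, the semistable $\dbar$-operators form an open
set for the $C^\infty$ topology. The classifying map from this set to $P$ is
continuous.

\item[(c)] The pairs $(V,\alpha)$, with $V$ unitary flat of given rank,
$\alpha\in\cH_V$ and $\|\alpha\|=1$, form a sequentially compact set for the
$C^\infty$ topology, modulo unitary gauge transformations.
\end{enumerate}
For (a) and (b), we twist by a sufficiently positive line bundle. Locally on the
parameter space, the global sections then form a vector bundle, and a frame of it
gives a holomorphic, resp.\ continuous, map to a Quot scheme. Stability and
semistability are Zariski open conditions there, and the map to $P$ is a morphism on
the semistable locus. Fact (c) follows from the compactness of the space of unitary
representations and from elliptic estimates.

Fix an embedding of $P$ in a projective space with homogeneous coordinates $x$, and
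let $\omega_{\FS}:=i\ddbar\log|x|^2$.

\begin{lemme}\label{comparison}
There is a constant $c>0$ such that $\omega\geq c\,\omega_{\FS}$ on $P^s$.
\end{lemme}

\begin{proof}
Otherwise there are tangent vectors $\alpha_n$ at points $V_n\in P^s$, with
$\|\alpha_n\|=1$, whose Fubini--Study norms tend to infinity. By (c) we may assume
that the $V_n$ are given by operators $\dbar_n$ on a fixed Hermitian bundle, that
these converge to a polystable operator $\dbar_\infty$, and that the $\alpha_n$
converge. By (b) there is $\ep>0$ with the following property. For $n\gg0$, the
holomorphic discs $t\mapsto[\dbar_n+t\alpha_n]$ are defined for $|t|<\ep$, and take
values in a fixed coordinate ball around $[\dbar_\infty]$. This contradicts the
Cauchy inequalities.
\end{proof}

\subsection{The potential along linear families}
Fix $V\in P^s$ with its flat metric $h$, and a linear subspace $S\subset\cH_V$. On a
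curve every operator $\dbar+\alpha$ is integrable. So by (a) we have a meromorphic
map
\[
e:S\dashrightarrow P,\qquad e(\alpha):=[V_\alpha].
\]
It is holomorphic on the set $S^s$ where $V_\alpha$ is stable, and its differential
at the origin is the inclusion of $S$ in $\cH_V$.

Let $F(\alpha,k)$ be the curvature of the Chern connection of $(V_\alpha,k)$. For a
path of metrics $k_s$ from $k'$ to $k$, Donaldson's functional is
\[
M_\alpha(k,k'):=\int_0^1\!\!\int_C i\tr\big(u_s\,F(\alpha,k_s)\big)\,ds,
\qquad u_s:=k_s^{-1}\dot k_s .
\]
It does not depend on the path, so it is additive. It is convex along the paths
$k'e^{su}$, and hence $M_\alpha(k,k')\geq0$ whenever $k'$ is flat on $V_\alpha$, see
\cite{Don85}.

For $\alpha\in S^s$, let $h_\alpha$ be a flat metric on $V_\alpha$. It is unique up
to a constant on each component of $C$, and these constants do not affect $M_\alpha$
since the degrees are zero. By the implicit function theorem we may choose
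$h_\alpha$ smoothly in $\alpha$, with $h_0=h$. We define
\[
\Phi(\alpha):=\|\alpha\|^2+M_\alpha(h_\alpha,h).
\]
Points (2) and (3) of the next statement are forms of well-known facts, see
\cite{Don87,ZT90}. We give the computation because the exact constants are needed.

\begin{proposition}\label{potential}
The function $\Phi$ has the following properties.
\begin{enumerate}
\item[\rm(1)] For every smooth metric $k$ on $V$ there is a real affine function
$\ell_k$ on $S$ such that $\Phi(\alpha)\leq\|\alpha\|_k^2+\ell_k(\alpha)$ on $S^s$.
We can take $\ell_h=0$.
\item[\rm(2)] We have $i\ddbar\Phi=e^*\omega$ on $S^s$.
\item[\rm(3)] We have $\Phi(\alpha)=\|\alpha\|^2+O(\|\alpha\|^4)$ near the origin.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $D'_s$ be the $(1,0)$-part of the Chern connection of $(V,k_s)$. With adjoints
taken for $k_s$, we have
\begin{equation}\label{curvature}
F(\alpha,k_s)=F(0,k_s)+D'_s\alpha-\dbar\alpha^*+[a,a^*]\,d\zeta\wedge d\bar\zeta .
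\end{equation}
Moreover $\frac{d}{ds}a^*=[a^*,u_s]$, and so
$\frac{d}{ds}\tr(aa^*)=\tr(u_s[a,a^*])$. Integrating along a path from $h$ to $k$,
we obtain
\[
M_\alpha(k,h)=\ell_k(\alpha)+\|\alpha\|_k^2-\|\alpha\|^2
\]
with $\ell_k$ real affine. By additivity,
\begin{equation}\label{change}
\Phi(\alpha)=\|\alpha\|_k^2+\ell_k(\alpha)+M_\alpha(h_\alpha,k).
\end{equation}
The last term is at most zero, which proves (1).
\smallskip

For (2), fix $\alpha_0\in S^s$. We use \eqref{change} with $k:=h_{\alpha_0}$, and we
write $\dbar_0:=\dbar+\alpha_0$. All norms and adjoints are now taken for $k$. For
$\beta\in S$ and $u$ self-adjoint, formula \eqref{curvature} for the operator
$\dbar_0$ and an integration by parts give
\[
M_{\alpha_0+\beta}(ke^u,k)
=\tfrac12\|\dbar_0u\|^2-2\rel\langle\beta,\dbar_0u\rangle
\]
up to terms of order three in $(\beta,u)$. The metric $h_{\alpha_0+\beta}$ minimizes
the left-hand side, and it depends smoothly on $\beta$. So up to terms of order
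three, $M_{\alpha_0+\beta}(h_{\alpha_0+\beta},k)$ is the minimum in $u$ of the
right-hand side.

Write $\beta=\beta_H+\dbar_0(w_1+iw_2)$, with $\beta_H$ harmonic and $w_1,w_2$
self-adjoint. Since $k$ is flat, the product $\langle\dbar_0w,\dbar_0u\rangle$ is
real for self-adjoint $w$ and $u$. The minimum is therefore attained at $u=2w_1$,
and it equals $-2\|\dbar_0w_1\|^2$. For $i\beta$ instead of $\beta$, it equals
$-2\|\dbar_0w_2\|^2$. The Levi form is the mean of these two values. Hence the Levi
form of $\Phi$ at $\alpha_0$ in the direction $\beta$ is
\[
\|\beta\|^2-\|\dbar_0w_1\|^2-\|\dbar_0w_2\|^2=\|\beta_H\|^2 .
\]
This is the square of the norm of $de_{\alpha_0}(\beta)$ for $\omega$.
\smallskip

Finally, $\alpha$ is harmonic, so \eqref{curvature} shows that
$F(\alpha,h)=O(\|\alpha\|^2)$. We can then write $h_\alpha=he^u$ with
$u=O(\|\alpha\|^2)$, and we get $M_\alpha(h_\alpha,h)=O(\|\alpha\|^4)$.
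\end{proof}

\begin{cor}\label{geodesic}
Let $Z\subset P$ be linear. Then the orthogonal complement of $TZ^\circ$ in
$TP^s|_{Z^\circ}$ is a holomorphic subbundle.
\end{cor}

\begin{proof}
Let $V\in Z^\circ$. By (2) and (3) for $S=\cH_V$, the form $\omega$ is K\"ahler and
$e$ is a holomorphic chart in which the Christoffel symbols vanish at $V$. In this
chart $Z$ is the linear subspace $T_VZ$. So the second fundamental form of $Z^\circ$
vanishes at every point, and the orthogonal complement is parallel.
\end{proof}

\subsection{The spectral norm}
Let $\lambda_1,\lambda_2,\dots$ be the eigenvalues of the matrix $a$, counted with
multiplicities. We define
\[
\nu(\alpha):=\int_C\sum_i|\lambda_i|^2\;i\,d\zeta\wedge d\bar\zeta ,
\]
and similarly for forms of type $(1,0)$. This quantity does not involve any metric.
It is continuous for uniform convergence, and it satisfies
$\nu(t\alpha)=|t|^2\nu(\alpha)$ and $\nu(\alpha^*)=\nu(\alpha)$. By Schur's
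inequality,
\begin{equation}\label{schur}
\nu(\alpha)\leq\|\alpha\|^2,\qquad
\text{with equality if and only if }[a,a^*]\equiv0 .
\end{equation}

\begin{lemme}\label{growth}
The function $\Phi$ extends to a psh function on $S$. For every $\alpha\in S$ we
have
\[
\Phi(\alpha)\leq\|\alpha\|^2\qquad\text{and}\qquad
\limsup_{R\to\infty}\frac{\Phi(R\alpha)}{R^2}\leq\nu(\alpha).
\]
\end{lemme}

\begin{proof}
By Proposition \ref{potential}, $\Phi$ is psh on $S^s$ and locally bounded from
above on $S$. So it extends, and the inequalities (1) remain valid on $S$. It
remains to check that $\inf_k\|\alpha\|_k^2\leq\nu(\alpha)$.

We use an area form on $C$ to view the integrands as functions. Let $\ep>0$. At any
given point we can put $a$ in triangular form and rescale the basis. This gives a
metric for which $\tr(aa^*)<\sum|\lambda_i|^2+\ep$ at this point, and hence nearby.
Thus there are finitely many smooth metrics $k_l$ on $V$ and a measurable partition
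$C=\bigsqcup A_l$, such that this inequality holds for $k_l$ on $A_l$.

Choose smooth partitions of unity $(\chi_l^{(n)})_l$ which converge almost
everywhere to the characteristic functions of the $A_l$. Set
$k^{(n)}:=\sum\chi_l^{(n)}k_l$. The convex combinations of the $k_l$ form a compact
family, so the integrands are uniformly bounded. By dominated convergence,
\[
\lim_n\|\alpha\|^2_{k^{(n)}}\leq\nu(\alpha)+\ep\,\mathrm{Area}(C).\qedhere
\]
\end{proof}

\begin{lemme}\label{scalar}
Let $V$ be primitive and let $\alpha\in\cH_V$. If $\nu(\alpha)=\|\alpha\|^2$, then
$\alpha$ is scalar.
\end{lemme}

\begin{proof}
We may assume that $C$ is connected and of positive genus. Its universal cover is a
disc or a plane. There, in a flat unitary frame, we have
$\alpha^*=A(\zeta)\,d\zeta$ with $A$ holomorphic. By \eqref{schur},
$[A(\zeta),A(\zeta)^*]=0$ for all $\zeta$.

The matrix $[A(\zeta),A(\zeta')^*]$ is holomorphic in $\zeta$, antiholomorphic in
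$\zeta'$, and zero on the diagonal. So it vanishes identically. A normal matrix is a
polynomial in its adjoint, and therefore the matrices $A(\zeta)$ commute with each
other. They are thus simultaneously diagonalizable. Their span is invariant under
conjugation by the monodromy, so the monodromy permutes their common eigenspaces.
Since $V$ is primitive, there is only one such eigenspace.
\end{proof}

\section{Technicalities II: a Schwarz lemma for linear subvarieties}\label{techII}

The manifolds $X_j$ again have arbitrary dimension. The main analytic result of this
article is the following.

\begin{thm}\label{schwarz}
Let $Z\subset P$ be a linear subvariety whose general point is primitive. Let
$f:Z\dashrightarrow W$ be a dominant rational map to a projective manifold of
dimension $m\geq1$, such that $K_W$ is pseudo-effective. Then at a general point
$z\in Z$, the differential $df$ maps the space of scalar vectors of $T_zZ$ onto
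$T_{f(z)}W$.
\end{thm}

\noindent
By Remark \ref{restriction}, we can and will assume that $Y=C$ is a union of curves.

\subsection{The Jacobian}
Embed $W$ in a projective space, and let $\omega_W$ be the restriction of the
Fubini--Study form. The map $f$ is given by homogeneous polynomials $p_i(x)$ of some
degree $d$. We shrink $Z^\circ$ so that all its points are primitive, the $p_i$ have
no common zero on it, and $f$ is a submersion on it. Then on $Z^\circ$ we have
\begin{equation}\label{pullback}
f^*\omega_W=d\,\omega_{\FS}+i\ddbar\psi,\qquad
\psi:=\log\frac{\sum|p_i(x)|^2}{|x|^{2d}},
\end{equation}
and $\psi$ is bounded from above.

Since $K_W$ is pseudo-effective, it has a singular metric with semipositive
curvature. This amounts to a measure $\Omega$ on $W$ which is written
$e^{\varphi}d\lambda(y)$ in local coordinates $y$, with $\varphi$ psh and not
identically $-\infty$.

For $z\in Z^\circ$, let $S_z\subset T_zZ$ be the orthogonal complement of $\ker df$.
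It has dimension $m$. We denote by $\bS_z$ its unit sphere, and by $d\sigma$ the
invariant probability measure on $\bS_z$. We set
\[
v(z):=e^{\varphi(f(z))}\,\big|\det(df|_{S_z})\big|^2,\qquad
v^*:=\sup_{Z^\circ}v\in\,]0,+\infty].
\]
Here the determinant is computed in an orthonormal basis of $S_z$ and in the
coordinates $y$. The function $v$ does not depend on these choices.
\smallskip

Fix $z\in Z^\circ$, and apply the constructions of Section \ref{techI} to $S:=S_z$.
The map $e$ sends $S^s$ into $Z$. Indeed, the intersection of $S^s$ with a complex
line through the origin is connected, and near the origin it is mapped into $Z$ by
linearity. Let $S^\circ\subset S^s$ be the preimage of $Z^\circ$. It contains the
origin, and its complement in $S$ is analytic because $e$ is meromorphic.

Consider the meromorphic map $g:=f\circ e:S\dashrightarrow W$. In orthonormal
coordinates on $S$, write
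\[
g^*\Omega=J\,d\lambda,\qquad J=e^{\varphi\circ g}\,|\det dg|^2,\qquad J(0)=v(z).
\]
The map $g$ is holomorphic outside an analytic set of codimension at least two. So
$\log J$ extends to a psh function on $S$, or it is identically $-\infty$.
Determinants and traces of $(1,1)$-forms on $S$ are taken with respect to
$i\ddbar\|\alpha\|^2$.

The next lemma is a quantitative form of the classical Jacobian argument used in
\cite{KO75,CW16}.

\begin{lemme}\label{jensen}
Let $u$ be a psh function on $S$ which is smooth on $S^\circ$. Assume that
$\det(i\ddbar u)\geq cJ$ on $S^\circ$, for some $c>0$. Then for every $R>0$,
\[
\int_{\bS_z}u(R\alpha)\,d\sigma(\alpha)\geq u(0)+\big(c\,v(z)\big)^{1/m}R^2 .
\]
\end{lemme}

\begin{proof}
The inequality between arithmetic and geometric means gives
$\tr(i\ddbar u)\geq m(cJ)^{1/m}$ on $S^\circ$. This remains true on $S$ in the sense
of measures, because $u$ is psh and $S\setminus S^\circ$ has measure zero.

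Let $A(R)$ be the mean of the measure $\tr(i\ddbar u)$ over the ball of radius $R$
centred at the origin. The function $J^{1/m}$ is psh, so
$A(R)\geq m(c\,v(z))^{1/m}$. We conclude by Green's formula
\[
\int_{\bS_z}u(R\alpha)\,d\sigma(\alpha)-u(0)=\frac2m\int_0^R t\,A(t)\,dt .\qedhere
\]
\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{upper}
The number $v^*$ is finite, and for every $z\in Z^\circ$ we have
\begin{equation}\label{upperineq}
\Big(\frac{v(z)}{v^*}\Big)^{1/m}\leq\int_{\bS_z}\nu\,d\sigma .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{comparison} there is a constant $C_1$ such that
$d\,\omega_{\FS}\leq C_1\omega$ on $P^s$. The weights $\varphi$ are locally bounded
from above and $W$ is compact. So there is also a constant $c_0>0$, depending only
on $\Omega$ and $\omega_W$, such that $\det(g^*\omega_W)\geq c_0J$. Neither constant
depends on $z$.

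Consider the function $u:=C_1\Phi+\psi\circ e$ on $S^\circ$. By \eqref{pullback} and
Proposition \ref{potential}, it satisfies
\[
i\ddbar u\geq g^*\omega_W,\qquad u\leq C_1\|\alpha\|^2+\sup\psi .
\]
Hence it extends to a psh function on $S$ with the same upper bound. We apply Lemma
\ref{jensen}, divide by $R^2$ and let $R$ tend to infinity. This gives
$(c_0v(z))^{1/m}\leq C_1$ for all $z\in Z^\circ$, so $v^*$ is finite.
\smallskip

We now repeat the argument with the optimal constant. Let $\alpha\in S^\circ$, set
$z':=e(\alpha)$, and let $\mathrm{pr}:T_{z'}Z\to S_{z'}$ be the orthogonal
projection. Since $dg_\alpha=df\circ\mathrm{pr}\circ de_\alpha$, we have
\[
J(\alpha)=v(z')\,\big|\det(\mathrm{pr}\circ de_\alpha)\big|^2
\leq v^*\det(e^*\omega)(\alpha)=v^*\det(i\ddbar\Phi)(\alpha).
\]
Lemma \ref{jensen} for $u=\Phi$ and $c=1/v^*$ therefore gives
\[
\Big(\frac{v(z)}{v^*}\Big)^{1/m}
\leq\int_{\bS_z}\frac{\Phi(R\alpha)}{R^2}\,d\sigma(\alpha).
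\]
By Lemma \ref{growth} the integrand is at most $1$, and its upper limit as
$R\to\infty$ is at most $\nu(\alpha)$. Fatou's lemma gives \eqref{upperineq}.
\end{proof}

\subsection{The lower bound}
For $z\in Z^\circ$ we set
\[
\rho(z):=\Big(\int_{\bS_z}\nu^{-m}\,d\sigma\Big)^{-1}.
\]
The function $\nu$ is continuous and at most $1$ on $\bS_z$. So $0\leq\rho(z)\leq1$,
and $\rho(z)=1$ if and only if $\nu\equiv1$ on $\bS_z$.

We need the following theorem of Berndtsson \cite{Ber98}, see also \cite{Ber06}.
\emph{Let $D$ be a ball and let $\phi(z,\xi)$ be a psh function on $D\times\CC^m$,
invariant under $\xi\mapsto e^{i\vartheta}\xi$. Then
$-\log\int_{\CC^m}e^{-\phi(z,\xi)}d\lambda(\xi)$ is psh on $D$, or identically
$-\infty$.}

\begin{proposition}\label{lower}
The function $v\rho$ is constant on $Z^\circ$.
\end{proposition}

\begin{proof}
We work on a small ball $D\subset Z^\circ$, which $f$ maps into a chart of $W$ with
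coordinates $y_1,\dots,y_m$. Extend the covectors $d(y_i\circ f)$ by zero on the
orthogonal complement of $TZ$. By Corollary \ref{geodesic}, this gives holomorphic
sections $\theta_i$ of $T^*P^s|_D$, that is, holomorphic families of Higgs fields.
At the point $z$, they form a basis of the space $\{\alpha^*:\alpha\in S_z\}$, and
their Gram determinant is $|\det(df|_{S_z})|^2$.

The sum of the squared moduli of the roots of a monic polynomial is a continuous psh
function of its coefficients. We apply this to the characteristic polynomial of
$\sum\xi_i\theta_i(z)$ at each point of $C$, and we integrate over $C$. It follows
that
\[
\phi(z,\xi):=\nu\Big(\sum_i\xi_i\theta_i(z)\Big)
\]
is psh on $D\times\CC^m$. It is clearly invariant under rotations of $\xi$. Passing
to an orthonormal basis and then to polar coordinates, we find
\[
\pi^{-m}\int_{\CC^m}e^{-\phi(z,\xi)}\,d\lambda(\xi)
=\big|\det(df|_{S_z})\big|^{-2}\int_{\bS_z}\nu^{-m}\,d\sigma .
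\]
Hence
\[
\log(v\rho)=\varphi\circ f
-\log\Big(\pi^{-m}\int_{\CC^m}e^{-\phi}\,d\lambda\Big).
\]
By Berndtsson's theorem, $\log(v\rho)$ is psh on the connected manifold $Z^\circ$,
or identically $-\infty$. It is bounded from above by $\log v^*$, which is finite by
Proposition \ref{upper}. So it extends to a smooth projective compactification of
$Z^\circ$, and it is constant by the maximum principle.
\end{proof}

\subsection{End of the proof of Theorem \ref{schwarz}}
Choose points $z_n\in Z^\circ$ such that $v(z_n)\to v^*$, and orthonormal bases
$\alpha_{n,1},\dots,\alpha_{n,m}$ of the spaces $S_{z_n}$. By fact (c) of Section
\ref{techI}, we may assume that these forms take values in the endomorphisms of a
fixed Hermitian bundle, and that they converge uniformly. The limit of $z_n$ in $P$
need not belong to $Z^\circ$, but this plays no role.

The functions $\nu_n(\xi):=\nu(\sum\xi_i\alpha_{n,i})$ then converge uniformly on
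the unit sphere of $\CC^m$ to a continuous function $\nu_\infty\leq1$. By
\eqref{upperineq}, the mean of $\nu_\infty$ is equal to $1$. So $\nu_\infty\equiv1$,
and therefore $\rho(z_n)\to1$.

This shows that the constant of Proposition \ref{lower} is $v^*$. For every
$z\in Z^\circ$ we deduce
\[
v^*=v(z)\rho(z)\leq v^*\rho(z),
\]
so that $\rho(z)=1$. In other words, $\nu(\alpha)=\|\alpha\|^2$ for all
$\alpha\in S_z$. By Lemma \ref{scalar}, the space $S_z$ consists of scalar vectors.
Since $df$ maps $S_z$ onto $T_{f(z)}W$, the theorem is proved.\qed

\section{Support loci: the main theorem and its proof}

\subsection{The structure of linear subvarieties}

\begin{thm}\label{structure}
Let $Z\subset P=\prod N(X_j,s_j)$ be a linear subvariety whose general point is
primitive. Then there exist an abelian subvariety $B\subset\prod\Pic^0(X_j)$ and a
rationally connected subvariety $F\subset Z$, such that the tensor product defines a
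finite surjective morphism $B\times F\to Z$. The determinants are constant on $F$,
and the general point of $F$ is primitive.
\end{thm}

\begin{proof}
Consider the morphism $\delta:Z\to\prod\Pic(X_j)$ given by $(V_j)\mapsto(\det V_j)$.
We shrink $Z^\circ$ so that its points are primitive, and so that $d\delta$ has rank
$\dim\delta(Z)$ on it. For $V\in Z^\circ$ and $\alpha\in T_VZ$, we have
\begin{equation}\label{det}
\delta(V_{t\alpha})=\delta(V)\otimes\exp(t\tr\alpha),\qquad
d\delta(\alpha)=\tr\alpha .
\end{equation}
Here $\exp$ is the exponential map from $\bigoplus H^{0,1}(X_j)$ to
$\prod\Pic^0(X_j)$, and the trace is taken on each $X_j$.
\smallskip

\noindent $\bullet$ \emph{The image of $\delta$.}
Fix $V\in Z^\circ$. Let $A$ be the Zariski closure of the subgroup
$\exp(d\delta(T_VZ))$, which is an abelian subvariety. By linearity, \eqref{det} and
analytic continuation, $\delta(Z)$ contains $\delta(V)\otimes A$. Since
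$\dim A\geq\dim d\delta(T_VZ)=\dim\delta(Z)$, we get $\delta(Z)=\delta(V)\otimes A$.
\smallskip

\noindent $\bullet$ \emph{The abelian factor.}
Let $B$ be the identity component of the preimage of $A$ under the isogeny
$(L_j)\mapsto(L_j^{\otimes s_j})$. We claim that $B\otimes Z=Z$.

If $A=0$ there is nothing to prove. Otherwise we apply Theorem \ref{schwarz} to
$\delta:Z\to\delta(Z)$, whose target has trivial canonical bundle. It shows that at
a general point $V$, the scalar tangent vectors are mapped onto $\Lie A$. The scalar
vector $(b_j\Id)$ is mapped to $(s_jb_j)$. Hence $T_VZ$ contains the vector
$(b_j\Id)$ for every $b=(b_j)\in\Lie B$. By linearity, $V\otimes\exp(tb)\in Z$ for
small $t$, and thus for all $t$. So $B\otimes V\subset Z$ for general $V$, and the
claim follows since $Z$ is closed.
\smallskip

\noindent $\bullet$ \emph{The rationally connected factor.}
Let $F$ be the irreducible component of a fibre of $\delta$ through a point of
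$Z^\circ$. At each point $V\in F\cap Z^\circ$ this fibre is smooth, so it coincides
with $F$ near $V$. Its tangent space there consists of the trace-free vectors of
$T_VZ$. By \eqref{det}, $F$ is a linear subvariety. Its general point is primitive,
and it has no nonzero scalar tangent vector at such a point.

Let $F\dashrightarrow W$ be the maximal rationally connected fibration of a
resolution of $F$, with $W$ smooth and projective \cite[IV.5]{Kol96}. Suppose that
$\dim W>0$. Then $W$ is not uniruled by \cite{GHS03}, and so $K_W$ is
pseudo-effective by \cite{BDPP13}. This contradicts Theorem \ref{schwarz} applied to
$F$. Therefore $W$ is a point, and $F$ is rationally connected.
\smallskip

\noindent $\bullet$ \emph{Conclusion.}
The morphism $B\times F\to Z$ has finite fibres. Indeed, for $(L,V)\in B\times F$
the point $\delta(L\otimes V)$ determines $L$ up to finitely many choices, and then
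$L\otimes V$ determines $V$. Finally $\dim B+\dim F=\dim A+\dim F=\dim Z$, so this
morphism is finite and surjective.
\end{proof}

\subsection{Proof of Theorem \ref{main} and of its corollaries}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\tau$ and $\wt Z\subset P_\tau$ be given by Lemma \ref{type}. By Proposition
\ref{islinear}, the subvariety $\wt Z$ is linear, and its general point is
primitive. Theorem \ref{structure} gives a finite surjective morphism
$B\times F\to\wt Z$. Its composition with the finite morphism $\Pi_\tau$ is
\eqref{mainmap}, and it has image $Z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corRC}]
The variety $Z$ contains a primitive bundle, so the type $\tau$ is trivial and
$\wt Z=Z$. The determinant is constant, so $B=0$ and $Z=F$.

If the monodromy of a bundle is Zariski dense in $\mathrm{SL}_r$, then so is each of
its subgroups of finite index. Such a subgroup acts irreducibly, and hence the
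bundle is primitive.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corkappa}]
If $\dim F>0$, then $B\times F$ is uniruled, and so is its finite image $Z$. If $F$
is a point, then $Z$ is a finite image of $B$. In both cases the Kodaira dimension
is at most zero.

Let $F'$ and $Z'$ be smooth projective models of $F$ and $Z$. The rational map
$B\times F'\dashrightarrow Z'$ is dominant, so the image of $\pi_1(B\times F')$ has
finite index in $\pi_1(Z')$. Since $F'$ is rationally connected, it is simply
connected, and this image is abelian.
\end{proof}

\begin{remark}
The following examples show the role of each ingredient of Theorem \ref{main}.
\begin{enumerate}
\item[(1)] Let $X$ be a curve of genus at least two and let $Z=N(X,r)$. Then $B$ is
the Jacobian, and $F$ is a moduli space of bundles with fixed determinant.

\item[(2)] Let $X$ be an abelian surface. The locus of bundles with trivial
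determinant in $N(X,2)$ consists of the sums $L\oplus L^{-1}$, and it is birational
to a K3 surface. So the morphism \eqref{mainmap} cannot be made birational, and
primitivity cannot be dropped from Corollary \ref{corRC}.

\item[(3)] Let $X$ be a curve of genus at least two, and let $\pi:X'\to X$ be the
\'etale double cover defined by a line bundle $U$ of order two. The support locus
$h^0(X,U\otimes\End E)\geq1$ in $N(X,2)$ is $\pi_*\Pic^0(X')$. Here the abelian
variety $B$ lives on the cover $X'$, and $F$ is a point.
\end{enumerate}
\end{remark}

\section{Chern classes of unitary flat bundles}

We end by showing that the factor $F$ is invisible in the Grothendieck group.

\begin{proposition}\label{K0}
In the situation of Theorem \ref{main}, the class of
$\bigoplus_j\pi_{j*}(L_j\otimes V_j)$ in $K_0(X)$ does not depend on the point
$(V_j)\in F$.
\end{proposition}

\begin{proof}
It suffices to show that for each $j$, the class of $V_j$ in $K_0(X_j)$ is constant
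on $F$. Any finite subset of a resolution of $F$ lies on a rational curve
\cite[IV.3.9]{Kol96}. So any two points of $F$ lie in the image of a morphism
$\PP^1\to F$ which meets the stable locus. Let $\gamma:\PP^1\to N(X_j,s_j)$ be its
$j$-th component.

Over the stable locus, the quotient map $Q\to N(X_j,s_j)$ is a principal bundle
under a projective linear group. The Brauer group of $\CC(t)$ vanishes by Tsen's
theorem. Hence $\gamma$ is induced by a family of bundles over a dense open subset
of $\PP^1$. By Langton's theorem \cite[Theorem 2.B.1]{HL10}, this family extends to
a flat family of semistable sheaves over $\PP^1$. Its classifying map is $\gamma$,
because the moduli space is separated.

All points of $\PP^1$ have the same class in $K_0(\PP^1)$, so all members of the
family have the same class in $K_0(X_j)$. Finally, a semistable sheaf has the same
class as the associated polystable sheaf.
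\end{proof}

\begin{proof}[Proof of Theorem \ref{chern}]
The bundles in $N(X,r)$ with a given determinant form a support locus, which has
finitely many irreducible components. For a component which contains a primitive
bundle we have $B=0$, as in the proof of Corollary \ref{corRC}. By Proposition
\ref{K0}, the class in $K_0(X)$ is constant on such a component. The Chern classes
in the Chow ring depend only on this class.
\end{proof}

\begin{cor}
Assume that every connected \'etale cover of $X$ of degree at most $r$ has first
Betti number zero. Then the unitary flat bundles of rank $r$ on $X$ have only
finitely many classes in $K_0(X)$, and every irreducible component of a support
locus in $N(X,r)$ is rationally connected.
\end{cor}

\begin{proof}
The covers in Theorem \ref{main} have degree at most $r$, so $B=0$ and every
component is an image of a rationally connected variety. The first assertion follows
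from Proposition \ref{K0}, applied to the finitely many components of $N(X,r)$.
\end{proof}

\end{document}
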